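\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\cN{{\mathcal N}}
\def\cH{{\mathcal H}}
\def\cX{{\mathcal X}}
\def\cM{{\mathcal M}}
\def\cJ{{\mathcal J}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Infinite cascades from small data]{Asymptotic density of infinite cascades for the weakly nonlinear half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study small solutions of the defocusing half-wave equation
$$i\partial_tu-|D|u=|u|^2u$$
on the one dimensional torus. Let $\frac12<s<\frac32$. We prove that, for every $w\in H^s$ without negative Fourier modes, there are Cauchy data $\e w+o(\e)$ in $H^s$ whose solutions grow exponentially in $H^s$ for all positive times. Thus arbitrarily small data generate unbounded trajectories, and every solution of the cubic Szeg\H o equation is the weakly nonlinear limit of such trajectories.
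\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the large time behaviour of small solutions of the cubic half-wave equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{W}
i\partial_tu-|D|u=|u|^2u ,
\end{equation}
where $|D|$ multiplies the Fourier coefficient $\hat u(k)$ by $|k|$. We set $z=e^{ix}$ and $(u|v)=\int_\T u\bar v\,\frac{dx}{2\pi}$. The projectors onto the modes $k\ge0$, $k<0$ and $k>0$ are denoted by $\Pi_+$, $\Pi_-$ and $\Pi_>$, and we write $u_\pm=\Pi_\pm u$, $H^s_+=\Pi_+H^s$. Equation \eqref{W} is Hamiltonian. It preserves the energy $\frac12(|D|u|u)+\frac14\|u\|_{L^4}^4$ and the mass $Q=\|u\|_{L^2}^2$, and it is globally wellposed in $H^s$ for $s\ge\frac12$ \cite{GG3}. These conservation laws control the $H^{1/2}$ norm. The growth of a higher norm measures a transfer of energy to high frequencies.

G\'erard and Grellier proved in \cite{GG3} that a solution with datum of size $\e$ in $H^s_+$, $s>1$, is described up to times $c\,\e^{-2}\log\frac1\e$, in a moving frame, by the integrable cubic Szeg\H o equation
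\begin{equation}\label{S}
i\partial_tf=\Pi_+(|f|^2f).
\end{equation}
They deduced that the $H^s$ norm can be multiplied by a power of $\log\frac1\e$, and observed that this time interval is too short to produce large solutions. A second order approximation is due to Pocovnicu \cite{Po}. It was later shown in \cite{GG4} that generic smooth solutions of \eqref{S} are unbounded in $H^s$ for all $s>\frac12$, although every solution is almost periodic in $H^{1/2}$.

The existence of an unbounded trajectory of \eqref{W}, listed as an open problem in \cite{GG4}, was recently established by Chen \cite{Ch1}, who obtained exponential growth for $\frac12<s<\frac32$. These solutions are built on an explicit family of profiles in which the nonlinear frequencies balance the linear ones, and their energy exceeds $\frac12$, as can be read from \cite[Theorem 1.2]{Ch1}. This leaves two questions in the regime of \cite{GG3}. Can a small solution be unbounded? If so, near which solutions of \eqref{S} does this happen?

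Our main result shows that it happens near all of them.

\begin{theorem}\label{main}
Let $\frac12<s<\frac32$, $w\in H^s_+$ and $\nu>0$. There exist $\e_0,\gamma,C>0$ such that, for every $\e\in(0,\e_0)$, equation \eqref{W} has a solution $u\in C(\R,H^s)$ with
\begin{equation}\label{ball}
\|u(0)-\e w\|_{H^s}\le\nu\e
\end{equation}
which satisfies, for all $t\ge0$,
\begin{gather}
C^{-1}\e\,e^{(s-\frac12)\gamma_\e\e^2t}\le\|u(t)\|_{H^s}\le C\e\,e^{(s-\frac12)\gamma_\e\e^2t},\label{growth}\\
\|u_-(t)\|_{H^s}\le\nu\e,\qquad\|u(t)\|_{L^\infty}\le C\e,\label{bounds}
\end{gather}
where $\gamma_\e\to\gamma$ as $\e\to0$.

Furthermore, there is a solution $u^{\rm per}\in C(\R,H^3)$, periodic in time up to a phase factor, whose trajectory meets the ball \eqref{ball}, and such that, as $t\to+\infty$, $u(t)-u^{\rm per}(t)$ tends to $0$ in $L^2$ while its $H^{1/2}$ norm has a positive limit.
\end{theorem}

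Let us comment on this statement. First, the time scale in \eqref{growth} is the natural one, since a solution which remains $O(\e)$ in $L^\infty$ cannot grow faster than $e^{C\e^2t}$ in $H^s$.

Secondly, by \eqref{bounds} the negative modes stay small forever, and the cascade takes place among the modes governed by \eqref{S}. Yet a fixed amount of energy escapes to infinite frequency, so that the trajectory is not relatively compact in $H^{1/2}$. No solution of \eqref{S} behaves in this way.

Thirdly, the density we obtain is asymptotic as $\e\to0$. We do not prove that unbounded trajectories are generic at a fixed amplitude. The restriction $s<\frac32$ is the same as in \cite{Ch1}, where it is shown to be sharp for most of the solutions constructed there.

Theorem \ref{main} has the following consequence.

\begin{corollary}\label{coro}
Let $\frac12<s<\frac32$. Denote by $\mathcal T$ the set of data in $H^s$ for which $\|u(t)\|_{H^s}$ tends to infinity exponentially as $t\to+\infty$, and by $\mathcal P$ the set of data in $H^s$ for which $u$ is periodic up to a phase factor. For every $w\in H^s_+$,
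$${\rm dist}_{H^s}(\e w,\mathcal T)+{\rm dist}_{H^s}(\e w,\mathcal P)=o(\e)\quad\text{as }\e\to0 .$$
Moreover, for every small $\e$ and every $K\ge1$, some trigonometric polynomial of $H^s$ norm less than $\e$ generates a solution whose $H^s$ norm exceeds $K$ at a time $t\le C_s\e^{-2}\log(K/\e)$.
\end{corollary}

The last assertion is of the type proved in \cite{CKSTT} for the cubic Schr\"odinger equation on $\T^2$; see \cite{Ch3} for infinite cascades in that case. For the half-wave equation on the line we refer to \cite{Po,GLPR,Ch2}.

The mechanism is as follows. The full resonant system of \eqref{W} consists of two Szeg\H o equations coupled through the zero mode. Starting from a rational $w$, we add a wave of amplitude $\delta^{1/2}$ at frequency $-1$, and three singular values of size $\delta$ to the Hankel operators of $w$. A Poincar\'e--Birkhoff normal form shows that the wave acts as a catalyst. The three new singular values evolve as in the perturbed equation $i\partial_tf=\Pi_+(|f|^2f)+\alpha(f|1)$, and $\alpha$ is \emph{positive whatever $w$ is}. This is the sign for which Xu \cite{Xu} found exponentially growing solutions. We get a periodic solution of the resonant system and a cascade asymptotic to it, and we prove that both persist for \eqref{W}.

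In this last step we integrate backwards from $t=+\infty$, as in \cite{Ch1}. The negative frequency corrector and the transverse coordinate attached to the square of a Blaschke product also appear there, over a plane wave. Here the background is not explicit, and all estimates have to be uniform as $\e\to0$.

Section \ref{Lax} introduces the resonant system and collects the facts we need about Hankel operators. Corollary \ref{coro} is derived in Section \ref{seccoro}, and Section \ref{secproof} contains the proof of Theorem \ref{main}. An averaging lemma is proved in the appendix.

\section{The resonant system and its Lax pair}\label{Lax}

We denote by $\cX$ the algebra defined by the norm
$$\|u\|=\sum_k|\hat u(k)|+\|u\|_{H^{1/2}} .$$
It contains $H^r$ for $r>\frac12$. Put $N(u)=|u|^2u$. For $\mu>0$, the substitution $u(t)=\mu^{-1/2}e^{-it|D|}U(t/\mu)$ turns \eqref{W} into
\begin{equation}\label{Wmu}
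i\partial_tU=\cN(\mu t,U),\qquad\cN(\phi,U):=e^{i\phi|D|}N(e^{-i\phi|D|}U).
\end{equation}
Let $\cN(U)$ be the mean of $\cN(\phi,U)$ over $\phi\in\T$. Set
$$f=U_+,\quad b=(U|1),\quad Q_+=\|f\|_{L^2}^2,\quad q=\|U_-\|_{L^2}^2,\quad J=(N(U_-)|1).$$
Since $e^{-i\phi|D|}U=f(x-\phi)+U_-(x+\phi)$, the \emph{resonant system} $i\partial_tU=\cN(U)$ reads
\begin{equation}\label{R}
\begin{aligned}
i\partial_tf&=\Pi_+N(f)+2qf+J,\\
i\partial_tU_-&=2Q_+U_-+\Pi_-\big(2b|U_-|^2+\bar bU_-^2+N(U_-)\big).
\end{aligned}
\end{equation}
It reduces to \eqref{S} when $U_-=0$. It has the form $i\partial_tU=\partial\cH/\partial\bar U$, with
$$\cH=\tfrac12\|f\|_{L^4}^4+2Q_+q+2\Re(\bar bJ)+\tfrac12\|U_-\|_{L^4}^4 .$$
Both \eqref{Wmu} and \eqref{R} are invariant under phase rotations and under $x\mapsto-x$. They are also reversible. Namely, if $\mathcal R$ denotes the conjugation of all Fourier coefficients, then $\mathcal RU(-t)$ is a solution whenever $U(t)$ is.

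\begin{lemma}\label{average}
The following holds in $\cX$ and in $H^r$, $r>\frac12$, as $\mu\to\infty$.

{\rm(i)} Near a solution of \eqref{R} defined on a compact time interval, the flow of \eqref{Wmu} converges to the flow of \eqref{R} in $C^1$, uniformly on this interval.

{\rm(ii)} If $U(t)$ ranges over a bounded set of $C^1$ paths on a compact interval, the propagators of $i\dot r=D\cN(\mu t,U)r$ and of $i\dot r=D\cN(U)r$ differ by $O(1/\mu)$ in operator norm.
\end{lemma}

On $L^2_+$, consider the antilinear Hankel operators $H_fh=\Pi_+(f\bar h)$, $K_fh=H_f(zh)$, and the Toeplitz operator $T_{|f|^2}h=\Pi_+(|f|^2h)$. The identities
$$H_{-i\Pi_+N(f)}=[\tfrac i2H_f^2-iT_{|f|^2},H_f],\qquad K_{-i\Pi_+N(f)}=[\tfrac i2K_f^2-iT_{|f|^2},K_f]$$
of \cite{GG1}, \cite[Chapter 2]{GG4} imply that, along \eqref{R},
\begin{equation}\label{lax}
\begin{aligned}
\partial_tH_f&=[\tfrac i2H_f^2-iT_{|f|^2}-iq,H_f]-iH_J,\\
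\partial_tK_f&=[\tfrac i2K_f^2-iT_{|f|^2}-iq,K_f].
\end{aligned}
\end{equation}
Hence $K_f$ evolves by unitary conjugation. By symmetry, so does $K_{\check f}$, where $\check f=b+U_-(-x)$. In particular the manifolds
$$\cM_n=\{U:\ {\rm rank}\,K_f=n,\ {\rm rank}\,K_{\check f}=1\}$$
are invariant.

By Kronecker's theorem, ${\rm rank}\,K_f=n$ means that $f=p_1/p$, where $p_1,p$ are coprime polynomials whose larger degree is $n$, $p(0)=1$, and $p$ has no zero in the closed unit disc. Let $\Theta_f=z^n\bar p/p$. Then $\bar\Theta_ff$ has no positive mode, and $\ker K_f=\Theta_fL^2_+$. The infinitesimal variations of $f$ are the functions $p_2/p^2$ with $\deg p_2\le2n$. Therefore the tangent space $T_U\cM_n$ is the kernel of
$$\pi_Ur=\Big(\Pi_>(\bar\Theta_f^2\,r),\ \Pi_>\big(\bar\Theta_{\check f}^2\,r(-x)\big)\Big).$$
This operator maps $\cX$ onto $(\Pi_>\cX)^2$, and likewise for Sobolev spaces.

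\begin{lemma}\label{normal}
If $U$ solves \eqref{R} in $\cM_n$ and $i\dot r=D\cN(U)r$, then
$$\pi_{U(t)}r(t)=e^{-2iQt}\,\pi_{U(0)}r(0).$$
\end{lemma}

\begin{proof}
On $\ker K_f$, the operator $\frac i2K_f^2-iT_{|f|^2}-iq$ is the multiplication by $-i(|f|^2+q)$. So, by \eqref{lax}, $\ker K_{f(t)}=\Theta(t)L^2_+$, where
$$i\partial_t\Theta=(|f|^2+q)\Theta,\qquad\Theta(0)=\Theta_{f(0)} .$$
As $|\Theta|=1$, the quotient $\Theta(t)/\Theta_{f(t)}$ is independent of $x$. Averaging its logarithmic derivative over $\T$, we find that it equals $e^{-iQt}$. Now
$$i\partial_tr_+=\Pi_+\big(2(|f|^2+q)r_++f^2\bar r_+\big)+c_1(t)f+c_2(t)$$
for some scalars $c_1,c_2$, and $\bar\Theta$, $\bar\Theta f$, $\bar r_+$ have no positive mode. Hence $\Pi_>(\bar\Theta^2r)$ is constant in time. The second component is handled by symmetry.
\end{proof}

We finally recall the action-angle variables of \cite[Theorem 1.1]{GG2} and \cite[Theorem 2, Chapters 3 and 7]{GG4}. Call $f$ \emph{generic} if $H_f$ has finite rank $d$ and the positive eigenvalues $I_j$ of $H_f^2$ and $L_k$ of $K_f^2$ are simple. Then
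$$I_1>L_1>\dots>I_d>L_d\ge0,$$
where $L_d=0$ if $K_f$ has rank $d-1$. The projections $f_j$, $f'_k$ of $f$ on the eigenspaces are nonzero, and angles are defined by
\begin{equation}\label{angles}
H_ff_j=\sqrt{I_j}\,e^{i\varphi_j}f_j,\qquad K_ff_k'=\sqrt{L_k}\,e^{i\theta_k}f'_k ,
\end{equation}
the angle $\theta_d$ being absent if $L_d=0$. (The sign of $\theta_k$ is opposite to that of \cite{GG2}.) For given ranks these are global canonical coordinates on generic functions, in which $\dot\varphi_j=\partial_{I_j}\cH$ and $\dot\theta_k=-\partial_{L_k}\cH$. One has
\begin{gather}
Q_+=\sum(I_j-L_j),\quad\|f\|_{L^4}^4=\sum(I_j^2-L_j^2),\quad(f_j|1)=\sqrt{I_j}\,\nu_je^{-i\varphi_j},\label{trace}\\
\nu_j=\mathop{\rm Res}_{\lambda=I_j}\cJ(\lambda),\qquad\cJ(\lambda):=\big((\lambda-H_f^2)^{-1}1|1\big)=\frac1\lambda\prod_{j=1}^d\frac{\lambda-L_j}{\lambda-I_j}.\label{nu}
\end{gather}
Moreover the matrix
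\begin{equation}\label{inverse}
\mathsf C(z)=\left(\frac{\sqrt{I_j}\,e^{i\varphi_j}-\sqrt{L_k}\,e^{i\theta_k}z}{I_j-L_k}\right)_{1\le j,k\le d}
\end{equation}
is invertible for $|z|\le1$, and $f(z)$ is the sum of the entries of $\mathsf C(z)^{-1}$. Generic functions with $L_d>0$ are dense in $\{{\rm rank}\,H_f=d\}$ \cite[Theorem 7.1]{GG1}. Hence, as $d$ varies, they are dense in $H^s_+$.

\section{Proof of Corollary \ref{coro}}\label{seccoro}

By Theorem \ref{main}, for each $\nu>0$ both distances are at most $\nu\e$ when $\e$ is small. This is the first assertion.

Next take $w=0$ and $\nu=\frac12$. By \eqref{growth}, the solution given by the theorem has $H^s$ norm at least $2K$ at some time $t\le C_s\e^{-2}\log(K/\e)$. The flow at this time is continuous on $H^s$, so we may replace $u(0)$ by a Fourier sum of high order.

\section{Proof of Theorem \ref{main}}\label{secproof}

We fix $s'$ and $\eta>0$ with $s<s'<\frac32-3\eta$. Notice that $\eta<\frac13$.

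\subsection{First reduction}
Since $\nu$ is arbitrary, we may replace $w$ by a nearby function. We thus assume that $w$ is generic, with actions $I_1^0>L_1^0>\dots>I_n^0>L_n^0>0$, $n\ge1$, which are rationally independent. Let $Q^0$ be its mass, let $d_j$ be the value of $\sqrt{I_j}\,\nu_j$ at $w$, and set
$$\Gamma=\sum_{j=1}^n\frac{d_j^2}{2Q^0-I_j^0},\qquad R=\prod_{j=1}^n\frac{L_j^0}{I_j^0},\qquad\alpha=\frac{R^2}{2Q^0}>0 .$$
The number $\Gamma$ is a rational function of the actions, which tends to $0$ when $L^0\to I^0$. So we may also assume that
\begin{equation}\label{Gamma}
\Gamma\notin\{\tfrac12,\tfrac32\}.
\end{equation}

Let $\delta>0$ be small and $\sigma=\sqrt\alpha\,\delta$. We consider $U\in\cM_{n+1}$ such that $f$ is generic of rank $n+2$, with
$$I_{n+1}=\sigma^2+|\xi|^2,\quad L_{n+1}=\sigma^2,\quad I_{n+2}=m,\quad L_{n+2}=0,$$
where $\xi=|\xi|e^{-i\varphi_{n+1}/2}$ is defined up to sign. We write $\chi=\varphi_{n+2}$, and from now on $I,L,\varphi,\theta$ stand for the first $n$ components. The negative part is parametrized by
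\begin{equation}\label{left}
U_-=\frac{c_-\bar z}{1-p_-\bar z},\qquad c_-=\sqrt P\,(1-|p_-|^2)e^{-i\vartheta},\qquad p_-=\frac{\bar\psi e^{-i\vartheta}}{\sqrt P}.
\end{equation}
With $A=|\psi|^2$, summing geometric series gives
$$q=P-A,\qquad J=(P-A)\psi,\qquad\|U_-\|_{L^4}^4=P^2-A^2,$$
and $\Im(dU_-|U_-)=-P\,d\vartheta-A\,d\arg\psi$. Consequently
\begin{multline}\label{Ham}
\cH=\tfrac12\big(|I|^2-|L|^2+|\xi|^4+m^2+P^2-A^2\big)+\sigma^2|\xi|^2\\
+2(P-A)\big(Q_++\Re(\bar b\psi)\big),
\end{multline}
where $Q_+=\sum(I_j-L_j)+|\xi|^2+m$. Hamilton's equations include
$$\dot\chi=\partial_m\cH,\qquad\dot\vartheta=\partial_P\cH,\qquad i\dot\psi=-\partial_{\bar\psi}\cH,\qquad i\dot\xi=\tfrac12\partial_{\bar\xi}\cH .$$

The angles $\theta,\theta_{n+1},\vartheta$ do not appear in $\cH$, and we discard $\theta_{n+1}$. By \eqref{trace} and \eqref{nu}, $\cH$ is even in $\xi$ and smooth across $\xi=0$. On the invariant set $\{\xi=0\}$ the factor of index $n+1$ disappears from \eqref{nu}, and we recover exactly system \eqref{R} on an open subset of $\cM_n$.

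The rotation $U\mapsto e^{-i\omega}U$, generated by $Q=Q_++P-A$, adds $\omega$ to all angles and maps $(\psi,\xi)$ to $(e^{-i\omega}\psi,e^{-i\omega/2}\xi)$. The involution $\mathcal R$ changes the sign of all angles and conjugates $\psi$ and $\xi$.

\subsection{The Poincar\'e--Birkhoff normal form}
We work in a region where the scaled variables
\begin{equation}\label{scaled}
X=\frac{I-I^0}{\delta^2},\quad Y=\frac{L-L^0}{\delta^2},\quad Z=\frac{P-\delta}{\delta^2},\quad\frac\psi\delta,\quad\frac\xi\delta,\quad\frac m{\delta^2}
\end{equation}
are bounded, the last one lying in a compact subset of $(0,\alpha)$. Estimates $O(\delta^k)$ include derivatives with respect to these variables and to the angles. The Poisson bracket of $O(\delta^j)$ and $O(\delta^k)$ is $O(\delta^{j+k-2})$. Set
$$b_*=\frac{\sqrt{\sigma^2+|\xi|^2}\;\xi^2+\sqrt m\,(\sigma^2-m)e^{-i\chi}}{\sigma^2+|\xi|^2-m}.$$
This is the mean value of a generic function having only the three eigenvalues $\sigma^2+|\xi|^2>\sigma^2>m$.

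\begin{lemma}\label{NF}
There is a canonical transformation which commutes with phase rotations, with $\mathcal R$ and with $\xi\mapsto-\xi$, preserves $Q,L,P$, and brings $\cH$ into the form
\begin{align*}
&\tfrac12\big(|I|^2-|L|^2+|\xi|^4+m^2\big)+\sigma^2|\xi|^2+2Q_+(P-A)+(\tfrac12+\Gamma)P^2\\
&\qquad-4\Gamma PA+P^2\big(\alpha|b_*|^2+\Omega\big)+c_1A^2+c_2P^3+c_3P^4+O(\delta^5).
\end{align*}
Here the $c_j$ are constants and $\Omega$ is a linear form in $I-I^0$, $L-L^0$, $|\xi|^2+m$ and $A$. The transformation moves $I,\psi,\xi,m$ by $O(\delta^2)$, $O(\delta)$, $O(\delta^2)$, $O(\delta^3)$ respectively.
\end{lemma}

\begin{proof}
By \eqref{trace} and \eqref{nu}, $b=b_0+Rb_*+b_2+O(\delta^3)$, where $b_0=\sum d_je^{-i\varphi_j}$ and $b_2=\sum\Omega_je^{-i\varphi_j}$, the $\Omega_j$ being linear forms in $I-I^0$, $L-L^0$, $|\xi|^2+m$. Up to a constant, $\cH=\cH_0+\cH_2+\cH_3+\cH_4+O(\delta^5)$, with
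\begin{align*}
\cH_0&=I^0\cdot I-L^0\cdot L+2Q^0(P-A)+\tfrac12P^2,\qquad\cH_2=2P\Re(\bar b_0\psi),\\
\cH_3&=2P(Q_+-Q^0)+2PR\Re(\bar b_*\psi)-2A\Re(\bar b_0\psi),\\
\cH_4&=\tfrac12\big(|I-I^0|^2-|L-L^0|^2+|\xi|^4+m^2\big)+\sigma^2|\xi|^2-2(Q_+-Q^0)A\\
&\qquad-\tfrac12A^2+2P\Re(\bar b_2\psi)-2RA\Re(\bar b_*\psi).
\end{align*}
Denote by $\langle\cdot\rangle$ the average over $\varphi\in\T^n$ and $\arg\psi$. The frequencies $I_1^0,\dots,I_n^0,2Q^0$ of $\cH_0$ in these angles are rationally independent. Hence any trigonometric polynomial in these angles with zero average can be removed by the time one flow of a generating function of the same type. The generating functions below are phase invariant, odd under $\mathcal R$, even in $\xi$, and independent of $\theta,\vartheta$. This gives the stated invariance properties.

We first remove $\cH_2$. The corresponding flow fixes $\varphi,\xi,m,\chi$ and replaces $\psi$ by
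$$\psi'=\psi+P\psi_*,\qquad\psi_*=\sum_j\frac{d_je^{-i\varphi_j}}{2Q^0-I_j^0}.$$
It transforms $\cH_0+\cH_2$ exactly into $\cH_0+P^2\Re(\bar b_0\psi_*)$. A second flow, generated by $P^2$ times a function of $\varphi$, replaces the last term by its average $\Gamma P^2$. Altogether, $I$ is shifted by a combination of $P\psi$, $P\bar\psi$ and $P^2$ whose coefficients are trigonometric polynomials in $\varphi$. Since $Q_+-A$ is preserved, $\cH_3$ becomes
$$\cH_3'=2P(Q_+-Q^0-A)+2PR\Re(\bar b_*\psi')+2\big(P-\Re(\bar b_0\psi')\big)|\psi'|^2,$$
and
$$\langle\cH_3'\rangle=2P(Q_+-Q^0)-4\Gamma PA+c_2P^3 .$$
Terms which are linear in $b_*,\bar b_*$ have zero average, by phase invariance. Substituting the shifts of $I$ and $\psi$ in $\cH_4$, we see that the average of the transformed $\cH_4$ is the first line of $\cH_4$, plus terms of the types $P^2\Omega$, $A^2$ and $P^4$.

Next we remove $\cH_3'-\langle\cH_3'\rangle$ by a generating function $F_3=O(\delta^3)$. At order $\delta^4$, this adds to the average the mean of half the bracket of $\cH_3'-\langle\cH_3'\rangle$ with $F_3$. These two functions are cubic forms in $P,\psi,\bar\psi,b_*,\bar b_*$ with coefficients depending only on $\varphi$, and they contain $b_*$ only linearly, through $Pb_*$ and $P\bar b_*$.

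The bracket $\{b_*,\bar b_*\}$ is a constant. Indeed, $b_*$ is a Fourier coefficient, on a manifold which is locally invariant under the addition of constants. Therefore the new term is a combination of $P^4$, $P^2A$, $A^2$ and $P^2|b_*|^2$. The last monomial only comes from $2PR\Re(\bar b_*\psi)$, and its coefficient is found by completing the square:
$$-2Q^0|\psi|^2+2PR\Re(\bar b_*\psi)=-2Q^0\Big|\psi-\frac{PRb_*}{2Q^0}\Big|^2+\alpha P^2|b_*|^2 .$$
A last transformation removes the oscillating terms of order $\delta^4$.
\end{proof}

Let us pass to the scaled normal form variables \eqref{scaled}, keeping the names $\psi,\xi,m$. The symplectic form is divided by $\delta^2$. Up to a constant and to $O(\delta^5)$, the Hamiltonian is the sum of a linear form in $X,Y,Z,A,|\xi|^2+m$, depending on $\delta$, and of $\delta^4\mathcal K$, where
\begin{align*}
\mathcal K={}&\tfrac12(|X|^2-|Y|^2)+2Q_1(Z-A)+(\tfrac12+\Gamma)Z^2-4\Gamma ZA+c_1A^2\\
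&+\alpha|\xi|^2+\tfrac12(|\xi|^4+m^2)+\alpha|b_*|^2 .
\end{align*}
Here $Q_1=\sum(X_j-Y_j)+|\xi|^2+m$, and $\sigma^2$ is replaced by $\alpha$ in $b_*$. The linear form generates rotations which preserve $\mathcal K$. Put
$$T=\delta^{-2}.$$
Applying Gronwall's lemma in the rotating frame, we find that the flow at time $\tau T$, $|\tau|\le2$, is
\begin{equation}\label{flow}
{\rm Rot}_\delta^\tau\circ\big(\Phi_{\mathcal K}^\tau+O(\delta)\big),
\end{equation}
where $\Phi_{\mathcal K}$ is the flow of $\mathcal K$. We restrict $\delta$ to a sequence tending to $0$ along which the angles of ${\rm Rot}_\delta^1$ and the number $2(Q^0+\delta)T$ converge modulo $4\pi$.

\subsection{Periodic solutions}
From now on $\mu$ belongs to $\frac{2\pi}T\mathbb N$, so that \eqref{Wmu} is $T$-periodic in time.

\begin{proposition}\label{periodic}
For some $\delta>0$ there exist $\omega\in\R$, $\gamma>0$ and a solution $B$ of \eqref{R} in $\cM_n$, with $B(t+2T)=e^{-2i\omega}B(t)$, having the following properties.
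\begin{enumerate}
\item[(a)] For $\mu$ large, \eqref{Wmu} has a solution with $B_\mu(t+2T)=e^{-2i\omega}B_\mu(t)$, and $B_\mu\to B$ in $H^3$ uniformly in time.
\item[(b)] For $t\le\tau$, the propagator of $i\dot r=D\cN(B)r$ from time $\tau$ to time $t$ is $O(e^{\eta\gamma(\tau-t)/2})$ on $\cX$.
\item[(c)] With $\beta(t)=B_+(t,x=0)$ and $q(t)=\|B_-(t)\|_{L^2}^2$, the equation
\begin{equation}\label{ginfty}
i\dot g=\big(|\beta|^2+q+\tfrac12\sigma^2\big)g+\sigma\beta\bar g
\end{equation}
has a nonzero solution such that $g(t+2T)=\pm e^{-i\omega-\gamma T}g(t)$.
\item[(d)] Let $U$ be either $B$, or a solution of \eqref{R} in $\cM_{n+1}$ with $L_{n+1}=\sigma^2$ whose coordinates differ from those of $B$ by $O(e^{-\gamma t/4})$ as $t\to+\infty$. Then $U$ is defined on an interval $[t_*,\infty)$ such that
$$\|U(t_*)-w\|_{H^s}<\nu,\qquad\sup_{t\ge t_*}\|U_-(t)\|_{H^s}<\nu .$$
\end{enumerate}
\end{proposition}

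\begin{proof}
We use the classical shooting method for reversible systems. If $U(0)$ and $e^{i\omega}U(T)$ are fixed by $\mathcal R$, then $U(t+2T)=e^{-2i\omega}U(t)$, for \eqref{R} as well as for \eqref{Wmu}.

\smallskip\noindent\emph{Construction of $B$.}
Start with $\xi=0$, $\psi$ real and all angles equal to $0$. We require that, at time $T$, all angles equal $\omega$ and $e^{i\omega}\psi$ is real. Consider first the limit $\delta=0$ of \eqref{flow}, at $\psi=0$. Up to additive constants, $\varphi_j,\theta_j,\chi,\vartheta$ increase respectively by
$$X_j+2Z,\qquad Y_j+2Z,\qquad m+2Z,\qquad2Q_1+(1+2\Gamma)Z .$$
By \eqref{Gamma}, for each $m$ we can solve for $X,Y,Z,\omega$. Up to constants, the solution satisfies
$$X_j=Y_j=Q_1=(1-2\Gamma)Z=m,\qquad\omega=m+2Z .$$
The linearized flow multiplies $\psi$ by $e^{-i\omega'}$, where $\omega'=2Q_1+4\Gamma Z+{\rm const}$. Also $2QT=2Q_1+2Z+{\rm const}$ modulo $2\pi$. Along our family of solutions we thus have
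$$\omega'-\omega=-m+{\rm const},\qquad2QT-\omega=m+{\rm const}.$$
Fix $m\in(0,\alpha)$ such that neither number belongs to $\pi\Z$, and freeze $\omega$. The shooting equations are then nondegenerate in $(X,Y,m,Z)$, because $\Gamma\ne\frac32$, and in $\psi$, because $\sin(\omega'-\omega)\ne0$. For small $\delta$, the implicit function theorem provides a nearby nondegenerate solution $B$, with $\sin(2QT-\omega)\ne0$.

\smallskip\noindent\emph{Proof of {\rm(a)}.}
On the functions of $H^3$ with real Fourier coefficients, consider the map $U(0)\mapsto\frac1{2i}(1-\mathcal R)(e^{i\omega}U(T))$ defined by \eqref{R}. By the nondegeneracy just proved, its differential at $B(0)$ is an isomorphism between the $\mathcal R$-invariant parts of $T_{B(0)}\cM_n$ and $T_{e^{i\omega}B(T)}\cM_n$. At these two points $\pi$ commutes with $\mathcal R$. So, by Lemma \ref{normal}, the map induced on the quotients is the multiplication by $\sin(\omega-2QT)$. The differential is therefore invertible, and (a) follows from Lemma \ref{average} and the inverse function theorem.

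\smallskip\noindent\emph{Proof of {\rm(b)}.}
Let $\Psi_\delta$ be the map $U(0)\mapsto e^{2i\omega}U(2T)$, written in the scaled normal form variables, $\xi$ included. It fixes $B(0)$. By \eqref{flow}, it converges in $C^2$ on a fixed neighbourhood to a map $\Psi_0$. By parity, its differential at the fixed point splits into a block tangent to $\{\xi=0\}$ and a block acting on $\xi$.

For $\Psi_0$ the first block consists of a shear and a rotation, so that its eigenvalues have modulus one. To compute the second block, expand
$$|b_*|^2=m+\frac{2\sqrt{\alpha m}\,\Re(\xi^2e^{i\chi})-2m|\xi|^2}{\alpha-m}+O(|\xi|^4).$$
The variable $\xi_1=\xi e^{i\chi/2}$ is not affected by the rotations. Its linearized motion is governed by the quadratic form
$$\frac{2\alpha\sqrt{\alpha m}\,\Re(\xi_1^2)-m(3\alpha-m)|\xi_1|^2}{\alpha-m}.$$
This form is indefinite, since $\sqrt y\,(3-y)<2$ for $y=m/\alpha\in(0,1)$. Hence, for small $\delta$, the second block of $D\Psi_\delta$ has real eigenvalues of moduli $e^{-\gamma T}$ and $e^{\gamma T}$, where $\gamma T$ has a positive limit as $\delta\to0$. This defines $\gamma$.

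The monodromy operator $r(0)\mapsto e^{2i\omega}r(2T)$ on $\cX$ acts on $T_{B(0)}\cM_n$ as the first block. By Lemma \ref{normal}, it acts on the quotient as a scalar of modulus one. The spectral radius of its inverse is thus $1+o(1)$, which is less than $e^{\eta\gamma T}$ for small $\delta$. This is (b).

\smallskip\noindent\emph{Proof of {\rm(c)}.}
We show that \eqref{ginfty} has the same Floquet multipliers as the linearized equation for $\xi$, in the variables of \eqref{Ham}. Let $f=B_+$ and $H=H_f$. The number $\sigma^2$ is never an eigenvalue of $H^2$ or of $K_f^2$. Set
$$\cJ_0=\cJ(\sigma^2)\ne0,\qquad\cJ_1=\big((\sigma^2-H^2)^{-1}f|1\big).$$
By \eqref{trace} and \eqref{nu}, the part of $b$ which is quadratic in $\xi$ is $\sigma\cJ_0\xi^2-\cJ_1|\xi|^2$. So the linearized equation is
\begin{equation}\label{xi}
i\dot\xi=\big(\tfrac12\sigma^2+q-\Re(J\bar\cJ_1)\big)\xi+\sigma\cJ_0J\bar\xi .
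\end{equation}
For a constant function $y\in\C$ put $G=(\sigma+H)^{-1}y$, so that $(G|1)=\sigma\cJ_0y-\cJ_1\bar y$. Let $y$ evolve by
\begin{equation}\label{y}
i\dot y=(\tfrac12\sigma^2+q)y+J\,\overline{(G|1)} .
\end{equation}
The propagators of \eqref{xi} and \eqref{y} differ by a positive scalar factor. Differentiate $(\sigma+H)G=y$, using \eqref{lax} and $T_{|f|^2}1=H^21$. We get
$$\partial_tG=(\tfrac i2H^2-iT_{|f|^2}-iq)G-\tfrac i2(H+\sigma)y .$$
Moreover $H^2G=\sigma^2G+(H-\sigma)y$ and $T_{|f|^2}G=H^2G+|f|^2G-f\,\overline{HG}$. Hence
$$i\partial_tG=\big(|f|^2+q+\tfrac12\sigma^2\big)G+\sigma f\bar G,$$
and $G(t,x=0)$ solves \eqref{ginfty}.

The $\R$-linear map $y\mapsto G(x=0)$ is invertible. Indeed, given $y_1,y_2$, the function $f\bar G_j-y_j+\sigma G_j$ has only negative modes. Computing $f\bar G_1\bar G_2$ in two ways, we see that the same is true of
$$2i\sigma\Im(G_1\bar G_2)-y_1\bar G_2+y_2\bar G_1 .$$
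So the real function $\Im(G_1\bar G_2)$ has no positive mode. It is therefore constant, and equal to $\cJ_0\Im(y_1\bar y_2)$.

This invertible map is equivariant under $(f,y,G)\mapsto(e^{-2i\omega}f,e^{-i\omega}y,e^{-i\omega}G)$. Thus $g(0)\mapsto e^{i\omega}g(2T)$ is similar to a positive multiple of $\xi(0)\mapsto e^{i\omega}\xi(2T)$. Both maps have determinant one, so the multiple is $1$, and (c) follows.

\smallskip\noindent\emph{Proof of {\rm(d)}.}
Let $U\ne B$ be as in (d). We apply the strong stable manifold theorem \cite{HPS}, uniformly for the $C^2$ convergent family $\Psi_\delta$. It yields a curve through the fixed point, of size independent of $\delta$, tangent to the contracting direction of the $\xi$ plane and contracted by $\Psi_\delta$. Every orbit whose $j$-th iterate converges to the fixed point like $O(e^{-j\gamma T/2})$ eventually lies on this curve.

This applies to the orbit $e^{2ij\omega}U(2jT)$. Following it backwards on the curve, we reach a time $t_1$ at which the scaled variable $|\xi|$ lies between two positive constants independent of $\delta$. For $t\ge t_1$ the solution stays in the region \eqref{scaled}, where $\|U_-\|_{H^s}=O(\delta^{1/2})$ by \eqref{left}.

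At time $t_1$, undo the transformation of Lemma \ref{NF}. The matrix \eqref{inverse} has the form
$$\mathsf C(z)=\begin{pmatrix}\mathsf C_0(z)+O(\delta^2)&O(1)\\O(1)&\delta^{-1}\mathsf C_1(z)\end{pmatrix}.$$
Here $\mathsf C_0$ is the matrix of a point of the torus $\{I=I^0,\ L=L^0\}$ containing $w$, and $\mathsf C_1$ is the matrix of a generic function of rank two whose coordinates lie in a fixed compact set. By compactness, $\mathsf C_0^{-1}$ and $\mathsf C_1^{-1}$ are bounded on a fixed disc of radius larger than one. On this disc $\mathsf C^{-1}={\rm diag}(\mathsf C_0^{-1},0)+O(\delta)$. Hence $U(t_1)$ is at distance $O(\delta^{1/2})$ from the torus in $H^s$. The same holds for $B(0)$, with a scalar block $\mathsf C_1$.

On the torus, \eqref{R} is a linear flow with rationally independent frequencies $(I^0,L^0)$. So there is $T_w$, independent of $\delta$, such that each of its backward orbits comes within $\nu/2$ of $w$ before time $T_w$. Continuity of the flow on $[-T_w,0]$ gives (d) when $\delta$ is small.
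\end{proof}

The parameter $\delta$ is now fixed. In the sequel, constants may depend on $B$ but not on $\mu$.

\subsection{The concentrating profile}
Set $\tilde U(t,x)=U_+(t,x)+U_-(t,x+2\mu t)$. This change of unknown is isometric in $\cX$ and in $H^r$, and it transforms \eqref{Wmu} into
\begin{equation}\label{frame}
i\partial_t\tilde U=2\mu|D|\tilde U_-+N(\tilde U).
\end{equation}
For finite $\mu$, let $\beta(t)=\tilde B_\mu(t,0)$ and $V=|\beta|^2$. For $\mu=\infty$, let $\beta$ be as in (c) and $V=|\beta|^2+q$. By (a), $\beta$ and $V$ are bounded, and they converge weakly as $\mu\to\infty$ to their values at $\mu=\infty$. So the propagator of
\begin{equation}\label{g}
i\dot g=(V+\tfrac12\sigma^2)g+\sigma\beta\bar g
\end{equation}
converges locally uniformly. By (c), for large $\mu$ there is a solution with
$$g(t+2T)=\pm e^{-i\omega-\gamma_\mu T}g(t),\qquad|g(0)|=1,$$
where $\gamma_\mu\to\gamma$ and $g$ converges locally uniformly. Define, for $t\ge0$,
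$$\ell=|g|^2\simeq e^{-\gamma_\mu t},\qquad a=\sigma\frac g{\bar g},\qquad c=\bar\beta a+\sigma^2,\qquad\zeta(t)=-i\int_t^\infty c\,\ell\,d\tau .$$
Equation \eqref{g} gives
$$\dot\ell=i(c-\bar c)\ell,\qquad i\dot a=(2V-\sigma^2+c+\bar c)a .$$
In particular $\Re\zeta=\ell/2$, and clearly $|\zeta|\lesssim\ell$. Our profile is
$$v=aE,\qquad E=\frac{\ell z}{e^\zeta-z}=\ell\sum_{k\ge1}e^{-k\zeta}z^k .$$
One has $\|E\|\lesssim1$, $\|\partial_xE\|\lesssim\ell^{-1}$, and $\|E\|_{H^r}\simeq\ell^{\frac12-r}$ for $r\ge0$. Moreover $\|E\|_{H^{1/2}}\to1$ as $\ell\to0$. We shall use the exact identities
\begin{equation}\label{E}
\begin{gathered}
(1-z)E=\ell z+(1-e^\zeta)E,\qquad|E|^2=\frac\ell{e^\ell-1}(\ell+E+\bar E),\\
i\partial_tE=(\bar c-c)E+cE^2+c\ell E .
\end{gathered}
\end{equation}
Write $\equiv$ for equality modulo $O(\ell)$ in $\cX$. Then $(1-z)E\equiv0$ and $|E|^2\equiv E+\bar E$, whence
\begin{equation}\label{v}
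\begin{aligned}
i\partial_tv&\equiv a(2V+2\beta\bar a+\sigma^2)E+acE^2\\
&\equiv N(\beta+v)-N(\beta)+2(V-|\beta|^2)v-\bar a(\beta+a)^2\bar E .
\end{aligned}
\end{equation}

For finite $\mu$, the last term is compensated by a corrector. Set
$$v^\flat=-\frac{\bar a(\beta+a)^2}{2\mu}|D|^{-1}\bar E,\qquad W=\tilde B_\mu+v+v^\flat,$$
and let $F=i\partial_tW-2\mu|D|W_--N(W)$ be the error.

\begin{lemma}\label{error}
For $\ell\le\frac12$, we have $\|v^\flat\|_{H^{s'}}\lesssim\ell^{3\eta}$, $\|\partial_xW\|\lesssim\ell^{-1}$ and
$$\|v^\flat\|+\|F\|+\ell\|\partial_xF\|\lesssim\ell\log\tfrac1\ell .$$
\end{lemma}

\begin{proof}
The Fourier series show that $|D|^{-1}E$ and $|D|^{-1}E^2$ are $O(\ell\log\frac1\ell)$ in $\cX$, and that $|D|^{-1}E=O(\ell^{\frac32-s'})$ in $H^{s'}$. Since $\dot\beta=O(\mu)$, both $v^\flat$ and $\partial_tv^\flat$ are $O(\ell\log\frac1\ell)$ in $\cX$.

Next, $\tilde B_\mu-\beta$ is the product of $1-z$ and of a function which is bounded in $H^2$. By \eqref{E},
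$$N(\tilde B_\mu+v)-N(\tilde B_\mu)\equiv N(\beta+v)-N(\beta).$$
As $\tilde B_\mu$ solves \eqref{frame}, the bound on $F$ follows from \eqref{v}. In each of these explicit terms, a derivative in $x$ costs at most a factor $\ell^{-1}$.
\end{proof}

\subsection{The linearized flow}
The profile $v$ is not small in $\cX$. The next proposition shows that it nevertheless causes almost no growth backwards in time.

\begin{proposition}\label{linear}
There exist $\mu_0,t_0$ such that, for $\mu\ge\mu_0$ and $t_0\le t\le\tau$, the propagator $S(t,\tau)$ from time $\tau$ to time $t$ of
$$i\partial_tr=2\mu|D|r_-+DN(\tilde B_\mu+v)r$$
satisfies $\|S(t,\tau)\|_{\cX\to\cX}\lesssim(\ell(t)/\ell(\tau))^\eta$.
\end{proposition}

\begin{proof}
Up to an isometry, the equation is $i\dot r=D\cN(\mu t,B_\mu+v)r$. For $0<\kappa\le1$, let $v_\mu^\kappa$ be the profile obtained by replacing $(g,\zeta)$ by $(\sqrt\kappa\,g,\kappa\zeta)$. Then
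$$v(t+2jT)=e^{-2ij\omega}v_\mu^\kappa(t),\qquad\kappa=e^{-2j\gamma_\mu T}.$$
Let $S^\kappa$ be the propagator of $i\dot r=D\cN(B+v_\infty^\kappa)r$. We claim that
\begin{equation}\label{claim}
\limsup_{\kappa\to0}\|S^\kappa(0,\Lambda)\|_{\cX\to\cX}\le C\Lambda^3M,\qquad M:=e^{\eta\gamma\Lambda/2},
\end{equation}
with $C$ independent of $\Lambda\ge1$.

Assuming this, fix $\Lambda\in2T\mathbb N$ such that $C\Lambda^3M<\frac12e^{\eta\gamma\Lambda}$. On $[0,\Lambda]$, the paths $v_\infty^\kappa$ are bounded in $C^1$ with values in $\cX$, and $v_\mu^\kappa\to v_\infty^\kappa$ in $\cX$ uniformly in $t$ and $\kappa$. By Lemma \ref{average}(ii) and Gronwall's lemma, $\|S(j\Lambda,(j+1)\Lambda)\|\le e^{\eta\gamma_\mu\Lambda}$ for $\mu$ and $j$ large. The proposition follows by iteration.

Let us prove \eqref{claim}. We write $v,E,g,\ell$ for the objects with parameters $\kappa$ and $\mu=\infty$, and we take $\|r(\Lambda)\|=1$. The symbol $o(1)$ refers to $\kappa\to0$ at fixed $\Lambda$, uniformly in $r(\Lambda)$. The constants in $\lesssim$ do not depend on $\Lambda$.

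\smallskip\noindent\emph{Step 1: separation of scales.}
Let $r^0$ solve $i\dot r^0=D\cN(B)r^0$ with $r^0(\Lambda)=r(\Lambda)$. By (b), $\|r^0\|\lesssim M$. Recall that $\|v\|_{L^2}+\|(1-z)v\|=o(1)$ and $(v|1)=0$. Notice also that the commutator $[\Pi_>,z]$ is bounded from $L^2$ to $\cX$. Thus \eqref{R} gives
$$\big(D\cN(B+v)-D\cN(B)\big)r^0=\Sigma+o(1),$$
where $\Sigma=\Pi_>\Sigma$, $\|\Sigma\|\lesssim M$ and $\|\Sigma\|_{L^2}+\|(1-z)\Sigma\|=o(1)$. Let $\rho=\Pi_>\rho$ solve
\begin{equation}\label{model}
i\dot\rho=\mathcal L\rho+\Sigma,\qquad\mathcal L\rho:=\Pi_>\big(2(|\beta+v|^2+q)\rho+(\beta+v)^2\bar\rho\big),
\end{equation}
with $\rho(\Lambda)=0$. By Gronwall's lemma, $\|\rho\|$ is bounded at fixed $\Lambda$, and $\|\rho\|_{L^2}=o(1)$. Multiplying \eqref{model} by $1-z$ and using $(1-z)\bar\rho=-z\overline{(1-z)\rho}$, we get in the same way $\|(1-z)\rho\|=o(1)$.

Since $B_+-\beta$ is divisible by $1-z$, these bounds imply $D\cN(B+v)\rho=\mathcal L\rho+o(1)$. Hence $r=r^0+\rho+o(1)$, and it remains to estimate $\rho$.

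\smallskip\noindent\emph{Step 2: the transverse part.}
By \eqref{E}, the function
$$\Theta=e^{-\ell/2}\Big(1-\frac{e^\ell-1}\ell E\Big)\equiv1-E$$
has modulus one on $\T$, so that it is a Blaschke product of degree one. Moreover
$$\bar\Theta v\equiv-a\bar E,\qquad i\partial_t\Theta\equiv(cE+\bar c\bar E)\Theta\equiv(|\beta+v|^2-|\beta|^2)\Theta .$$
As in Lemma \ref{normal}, it follows that $\rho^\perp=\Pi_>(\bar\Theta^2\rho)$ satisfies
$$i\partial_t\rho^\perp=2V(t)\rho^\perp+\Pi_>(\bar\Theta^2\Sigma)+o(1).$$
Since $V(t)$ is a real number, $\|\rho^\perp\|+\|\partial_t\rho^\perp\|\lesssim\Lambda M$ for small $\kappa$.

\smallskip\noindent\emph{Step 3: the tangential part.}
The function $\rho^\top=\rho-\Theta^2\rho^\perp$ vanishes at time $\Lambda$ and solves \eqref{model} with a source of size $O(\Lambda M)$. It belongs to the orthogonal complement of $z\Theta^2L^2_+$ in $zL^2_+$, which is spanned by $E$ and $E^2$.

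Regard $v=\sigma g^2z/(e^\zeta-z)$ as a function of $(\sigma,g,\Im\zeta)$, with $\Re\zeta=|g|^2/2$. For $y\in\R\times\C\times\R$, its derivative in the direction $(\sigma y_1,gy_2,\ell y_3)$ is
$$a(y_1+2y_2)E-a(\Re y_2+iy_3)(E^2+\ell E).$$
We may write $\rho^\top$ uniquely in this form. The Fourier series of $E$ and $E^2$ show that $\|\rho^\top\|\simeq|y|$.

By \eqref{E} and \eqref{v}, every solution of the system formed by $\dot\sigma=0$, \eqref{g} and $\Im\dot\zeta=\ell\Re c$ yields a solution of
$$i\partial_tv=\Pi_>N(\beta+v)+2qv,$$
up to $\ell$ times a polynomial in $E$ whose coefficients are smooth functions of $(\ell,a,\beta,q)$. The linearization of this equation is $i\dot\rho=\mathcal L\rho$, and the derivative of the error in the above direction is $O(\ell|y|)$. Therefore $y$ obeys the linearized system of ordinary differential equations, with an error $O(\Lambda M)$ in $\dot y$. That is,
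\begin{align*}
\dot y_1&=O(\Lambda M),\\
i\partial_t(gy_2)&=(V+\tfrac12\sigma^2)gy_2+\sigma\beta\,\overline{gy_2}+|g|\,O(|y_1|+\Lambda M),\\
\partial_t(\ell y_3)&=\ell\,O(|y_1|+|y_2|+\Lambda M).
\end{align*}
The Floquet multipliers of \eqref{g} have moduli $e^{\pm\gamma T}$. So its propagator from $\tau$ to $t\le\tau$ is $O(|g(t)|/|g(\tau)|)$. Also $\int_t^\infty\ell\lesssim\ell(t)$. Integrating backwards from $\Lambda$, we obtain successively
$$|y_1|\lesssim\Lambda^2M,\qquad|y_2|\lesssim\Lambda^3M,\qquad|y_3|\lesssim\Lambda^3M .$$
This proves \eqref{claim}.
\end{proof}

\subsection{End of the proof}
We look for a solution $W+r$ of \eqref{frame} on $[t_0,\infty)$ by solving
$$r(t)=\int_t^\infty S(t,\tau)\,i\Big(N(W+r)-N(W)-DN(\tilde B_\mu+v)r-F\Big)(\tau)\,d\tau$$
among continuous paths with $\|r(t)\|\le\ell(t)^{1-\eta}$. By Lemma \ref{error}, the expression in parentheses is $O(\ell\log\frac1\ell)$, and its Lipschitz constant in $r$ is $O(\ell^{1-\eta})$. By Proposition \ref{linear}, the right hand side defines a contraction of this set if $t_0$ is large enough, independently of $\mu\ge\mu_0$. Let $r$ be its fixed point.

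To gain regularity, put $\Delta_hr=r(\cdot+h)-r$. This function solves the equation of Proposition \ref{linear} with a source bounded by a constant times
$$\ell^{1-\eta}\|\Delta_hr\|+\|\Delta_hW\|\,\|r\|+\|\Delta_hF\| .$$
By Lemma \ref{error}, the last two terms are
$$\lesssim\min(1,|h|/\ell)\,\ell^{1-\eta}\le|h|^{1-3\eta}\ell^{2\eta}.$$
We already know that $\|\Delta_hr\|\le2\ell^{1-\eta}$. So Duhamel's formula holds from $+\infty$, and $\sup_t\ell^{-2\eta}\|\Delta_hr\|$ is finite. For $t_0$ large, the first term of the source can be absorbed, and we get $\|\Delta_hr\|\lesssim|h|^{1-3\eta}\ell^{2\eta}$. Since $\cX\subset H^{1/2}$ and $s'<\frac32-3\eta$, this implies $\|r\|_{H^{s'}}\lesssim\ell^{2\eta}$.

We have thus constructed solutions $U_\mu$ of \eqref{Wmu} such that, for $t\ge t_0$,
\begin{equation}\label{final}
\|U_\mu-B_\mu-v\|\lesssim\ell^{1-\eta},\qquad\|U_\mu-B_\mu-v\|_{H^{s'}}\lesssim\ell^{2\eta}.
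\end{equation}
By global wellposedness, they belong to $C(\R,H^s)$. It remains to show that they pass near $w$.

\smallskip
From any sequence $\mu\to\infty$ we can extract a subsequence along which $U_\mu(t_0)$ converges in $H^s$. By Lemma \ref{average} and \eqref{final}, $U_\mu$ then converges in $H^s$, locally uniformly on $[t_0,\infty)$, to a solution $U$ of \eqref{R}. This solution satisfies \eqref{final} with $\mu=\infty$. We check that (d) applies to it.

Let $f=B_+$, and let $\mathsf P$ be the orthogonal projector onto $\C\,(e^\zeta-z)^{-1}$. The operator $K_v$ has the same range as $\mathsf P$, and its singular value is $\sigma+O(\ell)$. By \eqref{E}, $H_v-K_v=O(\ell)$. A unit vector in the range of $\mathsf P$ has Fourier coefficients $O(\ell^{1/2})$, and $f$ is smooth. Hence the products of $\mathsf P$ with $H_f$ or $K_f$, on either side, are $O(\ell^{1/2})$. So, in operator norm,
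\begin{equation}\label{spectra}
H_{U_+}^2=H_f^2+\sigma^2\mathsf P+O(\ell^{1/2}),\qquad K_{U_+}^2=K_f^2+\sigma^2\mathsf P+O(\ell^{1/2}).
\end{equation}
The spectrum of $K_{U_+}^2$ is conserved. Letting $t\to+\infty$, we see that its positive eigenvalues are exactly those of $K_f^2$ together with $\sigma^2$, all simple. Similarly $\|U_--B_-\|\to0$ forces the shifted Hankel operator of the negative part to have rank one. Thus $U$ lies in $\cM_{n+1}$, with $L_{n+1}=\sigma^2$.

The rank of $H_{U_+}$ is then at most $n+2$. By \eqref{spectra}, for large $t$ the operator $H_{U_+}^2$ has $n+2$ simple positive eigenvalues, within $O(\ell^{1/2})$ of $\sigma^2$ and of those of $H_f^2$. Hence $U_+$ is generic and $\xi=O(\ell^{1/4})$. The spectral projectors for the other positive eigenvalues of $H_{U_+}^2$ and $K_{U_+}^2$ are $O(\ell^{1/2})$-close to those of $H_f^2$ and $K_f^2$. On their ranges $H_v$ and $K_v$ are $O(\ell^{1/2})$, and $\|U-B\|_{L^2}\lesssim\ell^{1/2}$. By \eqref{angles} and \eqref{left}, all remaining coordinates of $U$ are $O(\ell^{1/2})$-close to those of $B$. Since $\ell\simeq e^{-\gamma t}$, property (d) applies and provides a time $t_*$.

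Choose $t_\mu\in\frac{2\pi}\mu\Z$ with $t_\mu\ge t_*$ and $t_\mu\to t_*$. Set
\begin{align*}
u(t)&=\mu^{-1/2}e^{-it|D|}U_\mu(t_\mu+t/\mu),\\
u^{\rm per}(t)&=\mu^{-1/2}e^{-it|D|}B_\mu(t_\mu+t/\mu).
\end{align*}
These are solutions of \eqref{W}. By Lemma \ref{average}, $U_\mu\to U$ in $H^s$ locally uniformly on $[t_*,\infty)$. By \eqref{final} and (a), the negative parts converge uniformly on this half-line. So (d) gives \eqref{ball} and the first bound in \eqref{bounds}, with $\e=\mu^{-1/2}$ and with a constant smaller than $\nu$.

Estimate \eqref{growth} and the $L^\infty$ bound follow from \eqref{final}, from $\|v\|_{H^s}\simeq\ell^{\frac12-s}$ and from $\|v\|\lesssim1$. On bounded intervals of the rescaled time, the lower bound in \eqref{growth} comes from the conservation of mass. The assertions about $u^{\rm per}$ follow from (d) applied to $B$, and from \eqref{final} together with $\|v\|_{L^2}\to0$ and $\|v\|_{H^{1/2}}\to\sigma$.

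Every sequence $\mu\to\infty$ thus has a subsequence along which these conclusions hold with fixed constants. Hence they hold with fixed constants for all large $\mu\in\frac{2\pi}T\mathbb N$. Finally, given a small $\e$, take the element $\mu$ of $\frac{2\pi}T\mathbb N$ closest to $\e^{-2}$. Then $\mu^{-1/2}=\e(1+O(\e^2))$, and Theorem \ref{main} holds with $\gamma_\e=\gamma_\mu/(\mu\e^2)$.\qed

\section{Appendix: the averaging lemma}

We prove Lemma \ref{average}. The spaces under consideration are algebras on which $e^{i\phi|D|}$ is a strongly continuous group of isometries. Hence
$$\mathcal G(\phi,U)=\int_0^\phi\big(\cN(\phi',U)-\cN(U)\big)\,d\phi'$$
is a continuous cubic polynomial in $U$. It is periodic in $\phi$, so its bounds are uniform in $\phi$. For a $C^1$ path $U$,
$$\cN(\mu t,U)-\cN(U)=\frac1\mu\Big(\frac d{dt}\big[\mathcal G(\mu t,U)\big]-D\mathcal G(\mu t,U)\dot U\Big).$$
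The integral of the left hand side over a bounded interval is therefore $O(1/\mu)$. In the same way, the integral of $(D\cN(\mu t,U)-D\cN(U))r$ is $O(\|r\|_{C^1}/\mu)$.

As long as a solution of \eqref{Wmu}, or of the linear equation in (ii), remains bounded, its time derivative is bounded independently of $\mu$. Gronwall's lemma then gives (ii), as well as the uniform convergence of the flows in (i). Applying (ii) along the solutions gives the convergence of the differentials.

\end{document}
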